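\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{construction}[lemma]{Construction}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\lead}{lead}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}

\title[Root graded groups and simple lattices]{Root graded groups of rank two and simple lattices on exotic buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct groups graded by the root systems $A_2$, $B_2$ and $G_2$ whose commutator relations do not come from any graded Lie ring. In particular, the coordinate ring of an $A_2$-graded group need not be alternative, and a $G_2$-graded group need not come from a cubic norm structure. The groups are finitely generated and simple, and they are non-uniform lattices on exotic Euclidean buildings of types $\tilde A_2$, $\tilde B_2$ and $\tilde G_2$.
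\end{abstract}

\maketitle

\section{Introduction}

A root graded group is generated by subgroups $U_\gamma$, indexed by a root system $\Phi$, which satisfy commutator relations and are permuted by Weyl elements. In rank at least three, these axioms force the $U_\gamma$ to be coordinatized by a ring or a closely related structure \cite{Shi,Wie}. For Lie algebras in characteristic zero this persists in rank two, where $A_2$ leads to alternative algebras \cite{BM} and $G_2$ to cubic norm structures \cite{BZ}.

For groups of rank two, one direction is known. Faulkner \cite{Fau83} obtained $A_2$-graded groups from alternative rings. Smet \cite{Smet} constructed root groups of type $G_2$ from cubic norm pairs, and De Medts and Wiedemann \cite{DMW} showed that every cubic norm structure yields a $G_2$-graded group. What remains is the converse: are these the only possible coordinates?

We show that they are not. The counterexamples also give a new class of simple groups acting on buildings. Call a $\Phi$-graded group \emph{of Lie type} if the leading terms of its commutator relations are the brackets of a $\Phi$-graded Lie ring (Definition \ref{def: lie type}). The groups built from cubic norm pairs are of Lie type by construction.

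\begin{thm*}[A]
Let $\Phi$ be $A_2$, $B_2$ or $G_2$. Let $q$ be a power of a prime $p\ge 7$, with $q\equiv 1 \bmod 3$ if $\Phi=G_2$. There exists a $\Phi$-graded group $\Gamma$ with the following properties.
\begin{enumerate}
\item $\Gamma$ is not of Lie type. For $\Phi=A_2$, it is coordinatized by a ring which is not alternative. For $\Phi=G_2$, its commutator relations are not those of any cubic norm pair.
\item $\Gamma$ is infinite, finitely generated and simple.
\item $\Gamma$ is a non-uniform lattice on an exotic Euclidean building of type $\tilde\Phi$ and thickness $q+1$.
\end{enumerate}
For $\Phi=A_2$ and for $\Phi=B_2$, there are $2^{\aleph_0}$ pairwise non-isomorphic such groups for each $q$.
\begin{proof}
See Theorem \ref{thm: main}.
\end{proof}
\end{thm*}

A \emph{lattice} on a locally finite building is a group acting with finite stabilizers $\Gamma_x$ such that $\sum 1/|\Gamma_x|$, taken over the orbits of vertices, converges. It is \emph{non-uniform} if there are infinitely many orbits. The building is \emph{exotic} if it is not the Bruhat--Tits building of a simple algebraic group over a local field.

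\subsection*{Root graded groups of rank two}
Every $A_2$-graded group has a unital coordinate ring. Faulkner \cite{Fau89} proved that this ring is alternative when it has sufficiently many suitable units; whether it always is was left open, see also \cite[Chapter 5]{Wie}. One of our coordinate rings is $\mathbb F_q[s]$ with a single change in the multiplication table of the monomials:
\[ s^n*s^n=s^{2n}+1\qquad (n\ge 2).\]

For $G_2$, cubic norm structures have been recovered under extra hypotheses. This was done for Moufang hexagons \cite{TW}, for a class of Tits hexagons \cite{MW}, and for root graded operator Kantor pairs without $3$-torsion \cite[Section 5.2]{Smet}. In the last setting the group comes with a graded Lie algebra on which it acts. Theorem (A) shows that this assumption cannot simply be dropped. Our example has no $3$-torsion, its long root groups are parametrized by $\mathbb F_q[t]$, and its short root groups by a free module of rank three. This module carries a norm, a trace and an adjoint, but $a^{\sharp\sharp}=N(a)a$ fails.

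\subsection*{Lattices on exotic buildings}
Exotic buildings of dimension two are abundant \cite{Ron86}, but lattices on them are hard to find. Uniform ones are known in types $\tilde A_2$ and $\tilde B_2=\tilde C_2$, see for instance \cite{Kan,CMSZ}. Bader, Caprace and L\'ecureux \cite{BCL} proved that uniform lattices on exotic $\tilde A_2$-buildings are not linear, and such lattices are conjectured to be virtually simple. Titz Mite and Witzel \cite{TMW} found simple uniform lattices in type $\tilde C_2$. The earlier simple lattices of Burger and Mozes \cite{BuMo} and of Caprace and R\'emy \cite{CR} act on products.

We know of no earlier non-uniform lattice on an irreducible exotic building of dimension two, and of no earlier lattice of any kind on an exotic $\tilde G_2$-building. Our results say nothing about uniform lattices.

\subsection*{Deforming a sector of groups}
Soul\'e \cite{Sou} showed that a Chevalley group over a polynomial ring acts on its building with a sector as fundamental domain, so that it is the direct limit of the stabilizers along this sector. We change the commutator relations in these stabilizers by terms of lower degree. The links of vertices only depend on the leading terms. The deformed complex of groups is therefore still non-positively curved, and in dimension two its development is again a building. The freedom to deform exists because, in rank two, few triples of positive roots add up to a root. Deformed commutator relations have been used before to build exotic twin buildings of non-affine type, see \cite{Bis}.

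For simplicity, we prove a geometric substitute for the Euclidean algorithm. It allows us to imitate the classical commutator argument for normal subgroups of $\SL_3$ over a ring \cite{Bass} without having matrices.

\subsection*{Outline}
Section \ref{sec: brackets} introduces the deformed brackets and the examples. In Section \ref{sec: building} we attach a group and a building to each such bracket and show that the group is root graded. In Section \ref{sec: normal} we prove that every nontrivial normal subgroup contains a long root element. Section \ref{sec: main} returns to the examples and proves Theorem (A).

\subsection*{Notation}
Throughout, $\Phi$, $p$ and $q$ are as in Theorem (A), and $F=\mathbb F_q$. The simple roots are $\alpha$ and $\beta$, with $\beta$ long; all roots of $A_2$ count as long. The highest root is $\theta$. The zero polynomial has degree $-\infty$.

\section{Deformed current algebras}\label{sec: brackets}

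\subsection{Admissible brackets}

We recall the twisted current algebra of type $\Phi$ and say which deformations of its bracket are allowed.

\begin{construction}
Let $\mathbf D$ be the split $F$-group in the table below, $\varphi$ a pinned automorphism of order $r$, and $\mathbf G$ its group of fixed points.
\[
\begin{array}{c|ccc}
\Phi & r & \mathbf D & \mathbf G\\ \hline
A_2 & 1 & \SL_3 & \SL_3\\
B_2 & 2 & \SL_4 & \mathrm{Sp}_4\\
G_2 & 3 & \mathrm{Spin}_8 & G_2
\end{array}
\]
Let $\mathbf H\subset \mathbf G$ be the fixed part of the pinned torus. Fix a primitive $r$-th root of unity $\omega\in F$. Write $\fd_n$ for the $\omega^n$-eigenspace of $\varphi$ in $\fd=\Lie(\mathbf D)$, so that $\fg=\fd_0$ is the Lie algebra of $\mathbf G$. The nonzero weights of $\mathbf H$ on $\fd$ form $\Phi$, and $\fd_{\gamma,n}$ denotes the $\gamma$-weight space of $\fd_n$. Put $\mathbb Z_\gamma=r\mathbb Z$ for long $\gamma$ and $\mathbb Z_\gamma=\mathbb Z$ for short $\gamma$. We use the following standard facts.
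\begin{itemize}
\item[(F1)] $\fd_{\gamma,n}$ is a line if $n\in\mathbb Z_\gamma$, and is $0$ otherwise.
\item[(F2)] $\fd_{\alpha,n}\oplus\fd_{\alpha+\beta,n}$ is the natural module for the $\SL_2$ attached to $\beta$.
\item[(F3)] If $\gamma$ and $\theta-\gamma$ are roots and $n\in\mathbb Z_\gamma$, then $[\fd_{\gamma,n},\fd_{\theta-\gamma,-n}]=\fg_\theta$. The sum of the positive weight spaces of $\fd$ has centre $\fg_\theta$.
\end{itemize}
The first part of (F3) is the nondegeneracy of the Heisenberg pairing in $\fd$.

Set $L=\bigoplus_{n\ge 0}\fd_n s^n\subset \fd[s]$, and write $[\cdot,\cdot]_0$ for its usual bracket. Degrees are taken in $s$. The weight spaces of $L$ are denoted by $L_\gamma$. We put $L^+=\bigoplus_{\gamma>0}L_\gamma$ and, for a simple root $\delta$, $L^\delta=\bigoplus_{0<\gamma\ne\delta}L_\gamma$.
\end{construction}

\begin{definition}\label{def: admissible}
An alternating, $F$-bilinear, $\mathbf G$-equivariant product $[\cdot,\cdot]$ on $L$ is an \emph{admissible bracket} if
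\begin{enumerate}
\item $[\xi,\eta]-[\xi,\eta]_0$ has degree less than $\deg\xi+\deg\eta$ for all nonzero $\xi,\eta$,
\item $[\xi,\eta]=[\xi,\eta]_0$ whenever $\xi\in\fg$,
\item the Jacobi identity holds on $L^+$.
\end{enumerate}
\end{definition}

Equivariance gives $[L_\gamma,L_{\gamma'}]\subset L_{\gamma+\gamma'}$. The Jacobi identity is not required on all of $L$.

\subsection{Admissible brackets from commutative algebras}

Our brackets are modelled on the Tits construction \cite{Tits66}, with the derivation algebra left out.

\begin{construction}\label{con: tits}
We define a $\mathbf G$-module $V$ and alternating equivariant maps $D:V\times V\to\fg$ and $\wedge:V\times V\to V$.
\begin{itemize}
\item For $r=1$, put $V=0$.
\item For $r=2$, put $V=\fd_1$, $D(x,y)=[x,y]$ and $x\wedge y=0$.
\item For $r=3$, let $\iota$ be a pinned involution of $\mathbf D$. It fixes $\fg$ pointwise, and we use it to identify $\fd_2$ with $V=\fd_1$. Put $D(x,y)=[x,\iota y]$ and $x\wedge y=\iota[x,y]$.
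\end{itemize}
For $r=3$, the Jacobi identity for three elements of $\fd_1$ reads
\begin{equation}\label{eq: cyclic}
D(x\wedge y,z)+D(y\wedge z,x)+D(z\wedge x,y)=0.
\end{equation}

Put $t=s^r$ and $k=F[t]$. Write the vector space $R=F[s]$ as $k\oplus R'$, where $R'$ is spanned by the remaining monomials, and let $\tau:R\to k$ be the projection. Then $L=(\fg\otimes k)\oplus(V\otimes R')$.

Suppose that $*$ is a commutative bilinear product on $R$ with unit $1$, such that $k*k\subset k$, $k*R'\subset R'$ and $\deg(s^m*s^n-s^{m+n})<m+n$. Define an alternating product on $L$ by
\begin{align*}
[x\otimes a,y\otimes b]&=[x,y]\otimes(a*b) && (x\in\fg),\\
[x\otimes a,y\otimes b]&=D(x,y)\otimes\tau(a*b)+(x\wedge y)\otimes(a*b-\tau(a*b)) && (x,y\in V).
\end{align*}
For the usual product of $F[s]$ this is $[\cdot,\cdot]_0$. In general it is therefore equivariant and satisfies (1) and (2) of Definition \ref{def: admissible}.
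\end{construction}

\begin{example}\label{ex: rings}
We use the following products.
\begin{itemize}
\item[($A_2$)] Choose $\epsilon_n\in F^\times$ for $n\ge2$. Put $s^n*s^n=s^{2n}+\epsilon_n$ for $n\ge 2$, and multiply all other pairs of monomials as usual.
\item[($B_2$)] Choose a sequence $(\epsilon_n)_{n\ge1}$ in $F$ which is not eventually periodic. Let $\epsilon:tk\to F$ be the linear map with $\epsilon(t^n)=\epsilon_n$. Put $a*b=ab+\epsilon(ab)$ for $a,b\in R'$, and $a*b=ab$ if $a\in k$.
\item[($G_2$)] Write $u=s$ and $v=s^2$, so that $R=k\oplus ku\oplus kv$. Let $*$ be $k$-bilinear with
\[ u*u=v+1,\qquad u*v=t,\qquad v*v=tu-v.\]
\end{itemize}
\end{example}

\begin{lemma}
The products of Example \ref{ex: rings} define admissible brackets.
\begin{proof}
The Jacobi identity only needs to be checked for three positive roots whose sum is a root. In $A_2$ there are none.

In $B_2$ the only triple is $(\alpha,\alpha,\beta)$. Since $[L_\alpha,L_\alpha]=0$, we must show that $[x\otimes a,[y\otimes b,z\otimes c]]$ is symmetric in $x\otimes a,\,y\otimes b\in L_\alpha$, for $z\otimes c\in L_\beta$. This is clear if $x,y\in\fg$. If exactly one of $x,y$ lies in $V$, the expression vanishes, because $2\alpha+\beta$ is not a weight of $V$. If both do, they are proportional, and $a*(bc)=abc+\epsilon(abc)$ is symmetric in $a$ and $b$.

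In $G_2$ the bracket is $k$-bilinear and equivariant, so $\fg\otimes k$ acts by derivations. It remains to consider $x\otimes a$, $y\otimes b$, $z\otimes c$ with $x,y,z\in V$. A sum of three positive short roots has $\alpha$-coefficient at least $3$, so it is not a weight of $V$. Hence
\[ [[x\otimes a,y\otimes b],z\otimes c]=D(x\wedge y,z)\otimes\tau((a*b)*c).\]
By \eqref{eq: cyclic}, it suffices that $\tau((a*b)*c)$ is symmetric on $R'$. This holds because
\[ (u*u)*v=(u*v)*u=tu,\qquad (u*v)*v=(v*v)*u=tv.\qedhere\]
\end{proof}
\end{lemma}

\subsection{The cubic norm in type \texorpdfstring{$G_2$}{G2}}

We write part of the $G_2$-bracket in the language of cubic norm structures. For $a,b\in R$, put
\begin{align*}
T(a,b)&=3\tau(a*b),\\
a\times b&=2a*b-3\tau(a)b-3\tau(b)a+9\tau(a)\tau(b)-3\tau(a*b),
\end{align*}
and $a^\sharp=\frac12a\times a$, $N(a)=\frac13T(a,a^\sharp)$.

\begin{lemma}\label{lem: layer}
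There are $k$-linear identifications $L_{\pm\alpha}\cong R$ and
\[ L_\beta\oplus L_{\beta+\alpha}\oplus L_{\beta+2\alpha}\oplus L_{\beta+3\alpha}\cong k\oplus R\oplus R\oplus k\]
under which $a\in L_\alpha$ and $a\in L_{-\alpha}$ act, respectively, as
\begin{align*}
X_a(b_0,b_1,b_2,b_3)&=(0,\ b_0a,\ a\times b_1,\ T(a,b_2)),\\
Y_a(b_0,b_1,b_2,b_3)&=(T(a,b_1),\ a\times b_2,\ b_3a,\ 0).
\end{align*}
\begin{proof}
Let $e_i,f_i$, for $i\in\mathbb Z/3$, be the Chevalley generators of $\fd$ at the outer nodes, with $\varphi$ acting as $i\mapsto i-1$ and $\iota$ as $i\mapsto -i$. The part of $\fd$ with $\beta$-coefficient $1$ has as basis the squarefree monomials in $x_0,x_1,x_2$. Here $e_i$ acts as multiplication by $x_i$ modulo $x_i^2$, and $f_i$ acts as $\partial/\partial x_i$. Put
\[ e^{(n)}=\sum\omega^{ni}e_i,\quad f^{(n)}=\sum\omega^{ni}f_i,\quad w_1^{(n)}=\sum\omega^{ni}x_i,\quad w_2^{(n)}=\sum\omega^{ni}x_{i-1}x_{i+1},\]
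and $w_0=1$, $w_3=x_0x_1x_2$. With $\kappa=\omega^{m-n}+\omega^{n-m}\in\{2,-1\}$, we have
\[ e^{(m)}w_0=w_1^{(m)},\qquad e^{(m)}w_1^{(n)}=\kappa\, w_2^{(m+n)},\qquad e^{(m)}w_2^{(-m)}=3w_3,\]
and $e^{(m)}w_2^{(n)}=0$ if $3\nmid m+n$. The same formulas hold for $f^{(m)}$ with each $w_i$ replaced by $w_{3-i}$.

Identify $a\in R$ with $e^{(0)}\otimes\tau(a)+e^{(1)}\otimes(a-\tau(a))$, and do the same for $f$, $w_1$ and $w_2$. Construction \ref{con: tits} then gives the stated formulas. Indeed, $a\times b$ equals $2ab$ on $k\times k$, $-ab$ on $k\times R'$, and $2(a*b-\tau(a*b))-\tau(a*b)$ on $R'\times R'$.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem: defect}
For $\lambda\in k$ and $a=\lambda+u$, we have
\[ N(a)=\lambda^3-\tfrac32\lambda+t,\qquad \tau\big(a^{\sharp\sharp}-N(a)a\big)=\tfrac14.\]
Moreover, $u\times(1\times u^\sharp)=t+u$, whereas $N(u)+T(u,1)u^\sharp=t$.
\begin{proof}
We have $u^\sharp=v-\frac12$, so $a^\sharp=(\lambda^2-\frac12)+b$ with $b=v-\lambda u$. This gives $N(a)=\tau(a*a^\sharp)=\lambda(\lambda^2-\frac12)+t-\lambda$. Since $\tau(b*b)=\lambda^2-2\lambda t$,
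\[\tau(a^{\sharp\sharp})=(\lambda^2-\tfrac12)^2-\tfrac12\tau(b*b)=\lambda N(a)+\tfrac14.\]
Finally, $1\times u^\sharp=-v-1$, $u\times v=-t$ and $u\times1=-u$.
\end{proof}
\end{lemma}

\section{The group and its building}\label{sec: building}

In this section and the next, we fix an arbitrary admissible bracket.

\subsection{A complex of groups over a sector}

We use the Lazard correspondence \cite[Chapter 10]{Khu}. If a Lie ring $\mathfrak n$ is killed by $p$ and nilpotent of class less than $p$, the Campbell--Hausdorff formula turns it into a group $\exp\mathfrak n$. Subgroups are then subrings, normal subgroups are ideals, and quotients correspond. Conjugation by $\exp\xi$ is $\exp(\ad\xi)$. The sum and the bracket are given by fixed group words. All of this applies to $L^+$, which has class at most $5$.

In a split reductive group, a unipotent radical of class less than $p$ of a parabolic subgroup is equivariantly isomorphic to $\exp$ of its Lie algebra \cite[Section 5]{Sei}. We use this as an identification.

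\begin{construction}
Let $Z$ be the centre of $\mathbf G(F)$; it is central in $\mathbf D$. Put $G=\mathbf G(F)/Z$, which is a finite simple group, and $H=\mathbf H(F)/Z$. For a simple root $\delta$, let $M_\delta\le G$ be generated by $H$ and $\exp\fg_{\pm\delta}$. By equivariance we can form
\[ U=\exp L^+,\qquad B=H\ltimes U,\qquad P_\delta=M_\delta\ltimes\exp L^\delta.\]
By Definition \ref{def: admissible}(2), $H\exp(\fg_\delta)\exp(L^\delta)$ is a common subgroup of $B$ and $P_\delta$. Likewise, the parts of degree $0$ of $B$ and $P_\delta$ are the standard Borel and parabolic subgroups of $G$. Let $\Gamma$ be the group generated by $G$, $P_\alpha$, $P_\beta$ and $B$, subject to these identifications only.
\end{construction}

\begin{construction}
Regard the roots as linear forms on a Euclidean plane. The lines $\gamma(x)=n$, for $n\in\mathbb Z_\gamma$, cut this plane into a Coxeter complex of type $\tilde\Phi$. Let $S$ be the sector $\alpha\ge0$, $\beta\ge0$.

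For $x\in S$, put $M_x=G$ if $x=0$, put $M_x=M_\delta$ if $x\ne0$ and $\delta(x)=0$, and put $M_x=H$ otherwise. Set
\[ L(x)=\bigoplus_{\gamma(x)>0}\{\xi\in L_\gamma:\deg\xi\le\gamma(x)\},\qquad \Gamma_x=M_x\ltimes\exp L(x).\]
By Definition \ref{def: admissible}(1), $\Gamma_x$ is a finite subgroup of $G$, $P_\delta$ or $B$, respectively. It only depends on the open cell containing $x$. If $x$ lies in the closure of the cell of $y$, then $\Gamma_y\le\Gamma_x$ under the identifications above. Thus the $\Gamma_x$ form a simple complex of groups over $S$, in the sense of \cite[II.12]{BH}.

For a given element of $B$, the interior points $x$ for which it lies in $\Gamma_x$ form a convex set containing a subsector. The analogous statement holds for $P_\delta$ along the wall $\delta=0$. Hence $\Gamma$ is the direct limit of the $\Gamma_x$.
\end{construction}

\subsection{The building}

We now show that the deformation does not affect the links.

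Let $x$ be a vertex of $S$ and $\Phi_x=\{\gamma:\gamma(x)\in\mathbb Z_\gamma\}$. Consider the subgroup of $\mathbf H\times\langle\varphi\rangle$ on which the characters $(\gamma,\gamma(x))$ vanish, for all $\gamma\in\mathbb Z\Phi$ with $\gamma(x)\in\mathbb Z$. It is diagonalizable, so the identity component $\mathbf D_x$ of its fixed points in $\mathbf D$ is reductive \cite[A.8.12]{CGP}. This group has maximal torus $\mathbf H$, root system $\Phi_x$ and root spaces $\fd_{\gamma,\gamma(x)}$.

Put $G_x=\mathbf D_x(F)/Z$. For a vector $w$, let $Q(w)\le G_x$ be the parabolic subgroup given by the roots $\gamma\in\Phi_x$ with $\gamma(w)\ge0$.

\begin{lemma}\label{lem: link}
The link of $x$ in the local development of the complex of groups is the spherical building of $G_x$. The group $\Gamma_x$ acts on it through a surjection $\Gamma_x\to Q(x)$.
\begin{proof}
Send $\xi\in L_\gamma\cap L(x)$ to its coefficient of $s^{\gamma(x)}$, which is $0$ if $\gamma\notin\Phi_x$. By Definition \ref{def: admissible}(1), this is an $M_x$-equivariant Lie homomorphism from $L(x)$ onto the Lie algebra of the unipotent radical of $Q(x)$. Since $M_x$ is a Levi subgroup of $Q(x)$, we obtain a surjection $\lead:\Gamma_x\to Q(x)$. Its kernel is generated by the $\exp\xi$ with $\xi\in L_\gamma$ and $\deg\xi<\gamma(x)$.

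Let $y=x+w\in S$ be close to $x$. Then $\Gamma_y$ contains this kernel. Its image is generated by $H$ and the root groups of $G_x$ with $\gamma(x)\ge0$ and $\gamma(w)\ge0$. Therefore
\[\Gamma_y=\lead^{-1}(Q(x)\cap Q(w)).\]
The directions $w$ pointing into $S$ form a fundamental domain for the Weyl group of $M_x$ in the standard apartment of $G_x$. By the Bruhat decomposition, they form a strict fundamental domain for $Q(x)$ on the building of $G_x$, with stabilizers $Q(x)\cap Q(w)$. So this building is the complex of cosets $\Gamma_x/\Gamma_y$, which is the link in question.
\end{proof}
\end{lemma}

\begin{theorem}\label{thm: building}
The groups $G$, $P_\alpha$, $P_\beta$ and $B$ embed in $\Gamma$. The group $\Gamma$ acts faithfully, preserving types, on a Euclidean building $X$ of type $\tilde\Phi$ and thickness $q+1$. The sector $S$ is a strict fundamental domain, with stabilizers $\Gamma_x$, and $\Gamma$ is a non-uniform lattice on $X$.
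\begin{proof}
We use \cite[Theorem II.12.28]{BH}. It concerns a simple complex of groups over a simply connected piecewise Euclidean complex with finitely many shapes. If all local developments are non-positively curved, then the local groups embed in the direct limit, and the corresponding development is CAT(0). By Lemma \ref{lem: link}, no link has a cycle of length less than $2\pi$, so the theorem applies. Let $X$ be the development. The groups $B$ and $P_\delta$ embed because they are increasing unions of groups $\Gamma_x$.

The complex $X$ is simply connected, and its links are the generalized polygons prescribed by the diagram $\tilde\Phi$. This diagram has no spherical subdiagram of rank three, so $X$ is a building by Tits' local characterization \cite{Tits81}, \cite[Theorem 4.9]{Ron89}. Its thickness is $q+1$ because the groups $\mathbf D_x$ are split. The action is faithful because $\Gamma_0=G$ acts faithfully on the link of $0$.

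Finally, $|\Gamma_x|\ge q^{\theta(x)/r}$, while $S$ has $O(n^2)$ vertices with $\theta(x)\le n$. Hence $\sum 1/|\Gamma_x|$ converges.
\end{proof}
\end{theorem}

We write $\pi:X\to S$ for the quotient map. It is an isometry on each cell, so it does not increase distances. In particular, $S$ is isometrically embedded in $X$.

\subsection{The root grading}

We follow the definition of \cite{Wie,DMW}.

\begin{definition}
A \emph{$\Phi$-grading} of a group is a generating family $(U_\gamma)_{\gamma\in\Phi}$ of nontrivial subgroups such that
\begin{enumerate}
\item for non-proportional $\gamma,\gamma'$, the commutator $[U_\gamma,U_{\gamma'}]$ lies in the group generated by the $U_{i\gamma+j\gamma'}$ with $i,j\in\mathbb Z_{>0}$;
\item for each $\gamma$, some element of $U_{-\gamma}U_\gamma U_{-\gamma}$ permutes the root groups as the reflection along $\gamma$ permutes the roots;
\item for each positive system $\Pi$ and each $\gamma\in\Pi$, the group $U_{-\gamma}$ meets $\langle U_{\gamma'}:\gamma'\in\Pi\rangle$ trivially.
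\end{enumerate}
\end{definition}

Let $\widetilde W\le G$ be the image of the $F$-points of the normalizer of $\mathbf H$.

\begin{proposition}\label{prop: graded}
The maps $\exp:L_\gamma\to\Gamma$ extend uniquely to negative roots in such a way that $n\exp(\xi)n^{-1}=\exp(n\xi)$ for all $n\in\widetilde W$. The groups $U_\gamma=\exp L_\gamma$ form a $\Phi$-grading of $\Gamma$.
\begin{proof}
For the first claim, it suffices to prove the formula when $\xi\in L_\gamma$ and both $\gamma$ and $n\gamma$ are positive. It holds for $n\in H$. Apply a reduced word for $n$ to $\gamma$ one letter at a time. All intermediate roots are positive, so each step is a relation in $P_\alpha$ or $P_\beta$.

The $U_\gamma$ generate $\Gamma$, since $G$ is generated by the $\exp\fg_\gamma$. The Weyl elements of $G$ give (2). Two non-proportional roots can be made positive simultaneously, so (1) follows from the grading of $L^+$.

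For (3), it suffices to show that $U\cap n_0Un_0^{-1}=1$, where $n_0$ represents the longest element $w_0$ of the Weyl group. Take $x$ in the interior of $S$ and put $x'=-w_0x$. The rays $\mathbb R_{\ge0}x$ and $n_0(\mathbb R_{\ge0}x')$ leave $0$ in opposite directions, so they form a geodesic line in $X$. An element of the intersection fixes all distant points on both rays, and hence the whole line. It therefore lies in two opposite Borel subgroups of $G$, that is, in $H$. Now $H\cap U=1$.
\end{proof}
\end{proposition}

\begin{lemma}\label{lem: fg}
The group $\Gamma$ is generated by $G$ and the finitely many root elements of degree at most $r$.
\begin{proof}
The subgroup they generate meets $U$ in a Lie subring. Suppose that it contains all root elements of degree less than $n$, where $n>r$. Using $\widetilde W$, it suffices to obtain every leading coefficient in degree $n$ for one root of each length.

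If $\alpha+\beta$ is short, bracket elements of $L_\beta$ of degree $r$ with elements of $L_\alpha$ of degree $n-r$, and use (F2). For $\theta$ we may assume $r\mid n$. Write $\theta$ as a sum of two roots, taken short if $r>1$. Bracket elements of degrees $1$ and $n-1$ in these root spaces, and use (F3).
\end{proof}
\end{lemma}

\section{Normal subgroups}\label{sec: normal}

\subsection{Rational chambers at infinity}

The boundary $\partial X$ is a generalized $m$-gon, with $m=3,4,6$ for $\Phi=A_2,B_2,G_2$. Let $C$ be the chamber of $\partial X$ determined by $S$. We call the $\Gamma$-translates of $C$, and their vertices, \emph{rational}. For $\SL_3(F[s])$ these are the flags defined over $F(s)$. We show that rational vertices can always be joined through rational chambers.

Fix a simple root $\delta$. Let $\sigma=\sigma_\delta$ denote both the unit vector of $S$ with $\delta(\sigma)=0$ and the corresponding vertex of $C$. Put $\Lambda=\Lambda_\delta=\langle B,P_\delta\rangle$, and let
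\[ h_\sigma(x)=\lim_{\nu\to\infty}\big(\nu-d(x,\nu\sigma)\big).\]
Since $\pi$ does not increase distances,
\begin{equation}\label{eq: bounded}
h_\sigma\le0\quad\text{on the orbit }\Gamma\cdot0.
\end{equation}

\begin{lemma}\label{lem: cusp}
\begin{enumerate}
\item Let $y\in S$. An open ball around $y$ lies in $\Lambda S$ if its radius is at most the distance from $y$ to the wall of $S$ other than $\delta=0$. It lies in $BS$ if its radius is at most the distance to both walls.
\item The stabilizer of $\sigma$ in $\Gamma$ is $\Lambda$, and it preserves $h_\sigma$. Every ray towards $\sigma$ has a subray in a $\Lambda$-translate of $S$.
\item If $\rho:[0,\infty)\to X$ is a geodesic ray with $\rho(\nu)=\nu\sigma$ for large $\nu$, then $\rho(0)\in\Gamma\cdot0$.
\end{enumerate}
\begin{proof}
(1) Let $S^\circ$ be $S$ with the other wall removed. We have $\Gamma_x\le\Lambda$ for all $x\in S^\circ$. So the sets $g\Lambda S^\circ$, for $g\in\Gamma/\Lambda$, are open and partition $\pi^{-1}(S^\circ)$. The ball is connected and lies in $\pi^{-1}(S^\circ)$, which proves the first claim. The second follows in the same way, using $B$ and the interior of $S$.

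(2) Each element of $B$ or $P_\delta$ fixes some ray towards $\sigma$ pointwise. Hence $\Lambda$ fixes $\sigma$ and preserves $h_\sigma$. If $g$ fixes $\sigma$, then $g(\nu\sigma)$ stays at bounded distance from $\nu\sigma$. By (1) it lies in $\Lambda S$ for large $\nu$, so $g\in\Lambda\Gamma_{\nu\sigma}=\Lambda$. For the same reason, any ray towards $\sigma$ contains a point $gy$ with $g\in\Lambda$ and $y\in S$. From there on it is $g(y+\mathbb R_{\ge0}\sigma)$.

(3) Suppose that $\rho$ agrees with the wall beyond a vertex $x\ne0$. The backward direction of $\rho$ at $x$ is opposite to $\sigma$ in the link of $x$. By Lemma \ref{lem: link}, $\Gamma_x$ acts on this link as the full stabilizer $Q(x)$ of $\sigma$, so it is transitive on such directions. It also fixes the wall beyond $x$. Thus a translate of $\rho$ agrees with the wall on one more edge. After finitely many steps we reach $0$.
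\end{proof}
\end{lemma}

We use the panel tree $\mathcal T$ of $\sigma$, see \cite[Chapter 10]{Ron89}. Its points are the rays towards $\sigma$, two rays being identified if they share a subray. Its ends correspond bijectively to the chambers of $\partial X$ containing $\sigma$. The rays in $S$ form a half-line $\mathcal S\subset\mathcal T$ with end $C$. Its origin $o$ is the wall $\delta=0$.

\begin{lemma}\label{lem: tree}
A geodesic ray in $\mathcal T$ which avoids $\Lambda o$ ends at a rational chamber.
\begin{proof}
Put $\mathcal H=B(\mathcal S\setminus\{o\})$. By Lemma \ref{lem: cusp}(2), the sets $g\mathcal H$ for $g\in\Lambda/B$ cover $\mathcal T\setminus\Lambda o$. They are open by Lemma \ref{lem: cusp}(1). They are disjoint because $\Gamma_y\le B$ for interior points $y$ of $S$. After a translation, the ray therefore stays in $\mathcal H$.

Consider the Busemann function of $\mathcal T$ which vanishes at $o$ and increases towards $C$. Each element of $B$ fixes a subray of $\mathcal S$, so this function is $B$-invariant, and hence positive on $\mathcal H$. Along a ray with any other end than $C$, it would tend to $-\infty$.
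\end{proof}
\end{lemma}

\begin{proposition}\label{prop: rational}
Any two rational vertices of $\partial X$ are joined by a path of at most $m$ rational chambers.
\begin{proof}
First suppose that the two vertices are distinct and not opposite. We show that the first chamber of the shortest path between them is rational; the same then follows for the whole path by induction. We may assume that the first vertex is $\sigma$. Write the second as $g\sigma'$, with $\sigma'$ a vertex of $C$, and put $h=h_{\sigma'}\circ g^{-1}$.

Choose an apartment of $X$ with $\sigma$ and $g\sigma'$ in its boundary. On it, $h_\sigma$ and $h$ are affine functions with non-proportional gradients. So $h$ tends to $+\infty$ along one half of the line $h_\sigma=0$. By \eqref{eq: bounded}, this half contains a ray $\ell$ which avoids $\Gamma\cdot0$.

The image of $\ell$ in $\mathcal T$ is a geodesic ray, whose end is the first chamber of the path from $\sigma$ to $g\sigma'$. A point with $h_\sigma=0$ and with image in $\Lambda o$ lies in $\Gamma\cdot 0$, by Lemma \ref{lem: cusp}(2) and (3). Hence the image of $\ell$ avoids $\Lambda o$, and Lemma \ref{lem: tree} applies.

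If the two vertices are opposite, start along any rational chamber containing the first one, and apply the previous case.
\end{proof}
\end{proposition}

\subsection{Root elements in normal subgroups}

For a simple root $\delta$ and $i\ge1$, let $U^\delta_i$ be generated by the $U_\gamma$ for which the coefficient of the other simple root in $\gamma$ is at least $i$. This group is normalized by $B$ and by $P_\delta$, so it is normal in $\Lambda_\delta$.

The next proof is the degree argument behind Nagao's theorem \cite{Nag}.

\begin{lemma}\label{lem: pingpong}
The centralizer of $U_1^\beta$ in $\Lambda_\beta$ is contained in $U_1^\beta$.
\begin{proof}
Consider the action on $U_1^\beta/U_2^\beta=L_\alpha\oplus L_{\alpha+\beta}$. Let $\Omega_1$ consist of the nonzero pairs $(\xi,\eta)$ with $\deg\xi\ge\deg\eta$, and $\Omega_2$ of the pairs with $\deg\xi<\deg\eta$.

An element of $B\setminus P_\beta$ acts, up to $H$, as $(\xi,\eta)\mapsto(\xi,\eta+[\zeta,\xi])$, with $\zeta\in L_\beta$ of positive degree. By (F2), $\deg[\zeta,\xi]=\deg\zeta+\deg\xi$. So such an element maps $\Omega_1$ into $\Omega_2$ and strictly raises the degree on $\Omega_1$. Elements of $P_\beta$ preserve degrees. Those outside $B$ map $\Omega_2$ into $\Omega_1$, again by (F2).

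An element of $\Lambda_\beta\setminus P_\beta$ can be written as $l_0b_1l_1\cdots b_nl_n$ with $n\ge1$, $b_i\in B\setminus P_\beta$ and $l_i\in P_\beta$, where $l_i\notin B$ for $0<i<n$. It raises the degree of every vector in $l_n^{-1}\Omega_1$, so it acts nontrivially. The centralizer thus lies in $P_\beta=M_\beta U_1^\beta$. Finally, $M_\beta$ acts faithfully on $\fg_\alpha\oplus\fg_{\alpha+\beta}$, because we have divided by $Z$.
\end{proof}
\end{lemma}

\begin{theorem}\label{thm: root element}
Every nontrivial normal subgroup $K$ of $\Gamma$ meets $U_\theta$ nontrivially.
\begin{proof}
Put $j=\lfloor m/2\rfloor$. Let $\sigma=\sigma_\beta$ if $\Phi=B_2$, and $\sigma=\sigma_\alpha$ otherwise.

We first claim that $U_\theta$ fixes the endpoint of every walk from $\sigma$ along $j$ rational chambers. By Lemma \ref{lem: cusp}(2), this endpoint is $g_1\cdots g_j\sigma_\beta$, where the $g_i$ lie alternately in $\Lambda_\alpha$ and $\Lambda_\beta$, and $g_j\in\Lambda_\alpha$. We have the chains
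\[ U_\theta\le U^\alpha_1\ \ (A_2),\qquad U_\theta=U_2^\beta\le U_1^\alpha\ \ (B_2),\qquad U_\theta=U_2^\alpha\le U_3^\beta\le U_1^\alpha\ \ (G_2).\]
In each of them, $g_i$ normalizes the $i$-th group written after $U_\theta$. Hence
\[(g_1\cdots g_j)^{-1}U_\theta\,(g_1\cdots g_j)\le U_1^\alpha\le B,\]
which proves the claim.

Now let $g\in K$. The vertices $\sigma$ and $g\sigma$ have the same type. By Proposition \ref{prop: rational}, going back and forth if necessary, they are joined by a walk along exactly $2j$ rational chambers. Its midpoint is a translate of $\sigma_\beta$, and is fixed by both $U_\theta$ and $gU_\theta g^{-1}$. So, for $z\in U_\theta$, the commutator $gzg^{-1}z^{-1}$ is conjugate to an element of $K\cap\Lambda_\beta$.

Suppose that $K\cap\Lambda_\beta=1$. Then $K$ centralizes $U_\theta$ and all its conjugates, and hence the simple group $G$. The only point of $X$ fixed by $G$ is $0$, because $G$ fixes no direction at $0$. So $K\le\Gamma_0=G$, and $K=1$ follows. This contradiction shows that $K\cap\Lambda_\beta\ne1$.

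If $K\cap U_1^\beta$ were trivial, $K\cap\Lambda_\beta$ would centralize $U_1^\beta$, contrary to Lemma \ref{lem: pingpong}. So $K\cap U$ is a nontrivial normal subgroup of the nilpotent group $U$, and meets its centre. The centre of $L^+$ is a sum of weight spaces. Applying (F3) to leading coefficients shows that it is $L_\theta$.
\end{proof}
\end{theorem}

\section{Simplicity and the failure of coordinatization}\label{sec: main}

From now on, the bracket comes from one of the products of Example \ref{ex: rings}.

\subsection{Simplicity}

Choose $0\ne e_\theta\in\fg_\theta$. The \emph{level} of a normal subgroup $K$ is
\[ I=\{c\in k:\exp(e_\theta\otimes c)\in K\}.\]
Conjugation by $H$ shows that this additive group is closed under multiplication by squares in $F$, so it is an $F$-subspace. Conjugation by $\widetilde W$ shows that any other long root gives the same $I$.

Since $K\cap U$ is an ideal of $L^+$, we have $k*I\subset I$. To see this, bracket two long root spaces in types $A_2$ and $G_2$, and bracket $L_\beta$ twice with $\fg_\alpha\otimes k$ in type $B_2$.

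In type $G_2$, the point is that the adjoint identity comes back in every proper quotient of $\Gamma$.

\begin{proposition}\label{prop: adjoint}
Let $\Phi=G_2$, and let $K$ be a normal subgroup of level $I\ne0$. If $a\in R$ and $N(a)$ is invertible modulo $I$, then $\tau(a^{\sharp\sharp}-N(a)a)\in I$.
\begin{proof}
Bracketing $IL_\beta$ with $L_\alpha$ and using $\widetilde W$ shows that $\exp(IL_\gamma)\subset K$ for all roots $\gamma$. We work in $\Gamma/K$. Let $E$ be the subgroup generated by the long root groups.

\textbf{Step 1.} Choose $a'\in R$ with $N(a)a'\equiv-a^\sharp \bmod IR$. Put $g=\exp(a')\exp(a)$, with $a'\in L_{-\alpha}$ and $a\in L_\alpha$. In the coordinates of Lemma \ref{lem: layer}, $\exp(X_a)$ sends $(1,0,0,0)$ to $(1,a,a^\sharp,N(a))$. Applying $\exp(Y_{a'})$ and reducing modulo $I$, we get
\[ y:=g\exp(1,0,0,0)g^{-1}=\exp(c,b,0,N(a))\]
for some $c\in k$ and $b=a+a'\times a^\sharp+N(a)a'^\sharp$. Note that
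\[ N(a)b\equiv N(a)a-a^{\sharp\sharp}\bmod IR.\]
Put $z=\exp(0,b,0,0)\in U_{\alpha+\beta}$. It commutes with $U_\beta$, $U_\theta$, $U_{\beta-\theta}$ and $U_{\theta-\beta}$, since adding $\alpha+\beta$ to any of these roots gives neither a root nor $0$. As $\theta-\beta=3\alpha+\beta$, it follows that $y\in Ez$.

\textbf{Step 2.} We show that $z\in E$. Put
\[\Sigma=\langle\exp\fg_\theta,\exp\fg_{-\theta}\rangle,\qquad \Delta=U_\beta U_{\beta-\theta},\qquad \Upsilon=g\exp(\fg_\beta\oplus\fg_{\beta-\theta})g^{-1}.\]
The group $\Sigma\le E$ normalizes $\Delta$, and $\fg_\beta\oplus\fg_{\beta-\theta}$ is its natural module. The element $g$ centralizes $U_{\pm\theta}$. Hence $\Sigma$ normalizes $\Upsilon$, and every nontrivial element of $\Upsilon$ is a $\Sigma$-conjugate of $y$.

Since $z$ centralizes $\Delta$, we have $y\Delta y^{-1}\le E$. So the group $E'$ generated by all $\Upsilon$-conjugates of $\Delta$ lies in $E$. It is normalized by $\Upsilon$ and by $\Sigma$. It contains the commutators of $y$ with $U_\beta$, and these fill $U_\theta$ because $N(a)$ is invertible modulo $I$. Thus $E'$ also contains $U_{-\theta}$. It then contains the commutators of $y$ with $\exp\fg_{-\theta}$, which form $g\exp(\fg_{\beta-\theta})g^{-1}$. Conjugating by $\Sigma$ gives $y\in E'$, and so $z\in E$.

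\textbf{Step 3.} We show that $z$ is central in $E$. The long root groups satisfy the Steinberg relations over the finite ring $A=k/I$. This gives a surjection $\St_3(A)\to E$ which is injective on root groups. We label the roots so that $\theta,\beta,\beta-\theta,\theta-\beta$ correspond to the positions $12,13,23,32$.

The ring $A$ is semilocal and generated by its units, so two classical facts apply. The map $\St_3(A)\to\SL_3(A)$ is surjective with central kernel \cite[Theorem 2.13]{Ste}. Every normal subgroup of $\SL_3(A)$ which does not consist of scalars contains an elementary matrix $e_{12}(c')$ with $c'\ne0$ \cite[Theorem 4.2]{Bass}. Taking a commutator with the Steinberg generator $x_{23}(1)$ removes any central factor. Hence the kernel of $\St_3(A)\to E$ maps to scalar matrices.

Lift $z$ to $\St_3(A)$. By Step 1, its matrix commutes with $e_{12}(1)$, $e_{13}(1)$, $e_{23}(1)$ and $e_{32}(1)$ up to scalars. Comparing traces shows that these scalars are $1$. The matrix is therefore scalar, and the lift lies in the second centre of $\St_3(A)$. This group is perfect, so the lift is central.

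\textbf{Step 4.} In particular, $z$ commutes with $\exp\fg_{-\beta}$. By the Lazard correspondence, for a positive system containing $-\beta$ and $\alpha+\beta$, the group $K$ contains $\exp[\fg_{-\beta},(0,b,0,0)]$. Bracketing with $\fg_\beta$ gives $\exp(0,b,0,0)\in K$, by (F2). Applying $X_1$ twice gives $T(1,1\times b)=6\tau(b)\in I$.
\end{proof}
\end{proposition}

\begin{remark}
In $k$ itself, $N(a)$ is invertible only for $a\in F^\times$, since $\deg N(a)=3\deg a$. This is why the argument imposes nothing on $\Gamma$.
\end{remark}

\begin{theorem}\label{thm: simple}
For each product of Example \ref{ex: rings}, the group $\Gamma$ is simple.
\begin{proof}
Let $K\ne1$ be normal, of level $I$. Then $I\ne0$ by Theorem \ref{thm: root element}. It suffices to prove $1\in I$. Indeed, $K$ then contains the simple group $G$. The ideal $K\cap U$ therefore contains $[\fg\cap L^+,L^+]\supset L_{\alpha+\beta}+L_\theta$, and so $K$ contains all root groups.

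In each case, $*$-multiplication by $t$ is the usual one. Hence $I$ is an ideal of the polynomial ring $k$.

($A_2$) Take a monic $c\in I$ of degree $n\ge2$. Then $\epsilon_n=c*s^n-cs^n$ is a nonzero constant in $I$.

($B_2$) For $c\in I$, bracket $\fg_\beta\otimes c$ twice with $V_\alpha\otimes s$. By (F2) and (F3), this gives $s*(sc)=tc+\epsilon(tc)\in I$. If $1\notin I$, then $\epsilon$ vanishes on $tI$. The sequence $(\epsilon_n)$ then satisfies a linear recurrence over a finite field, so it is eventually periodic. This was excluded.

($G_2$) Each of the finitely many maximal ideals containing $I$ has a residue field with more than three elements. By the Chinese remainder theorem, we can choose $\lambda\in k$ such that $N(\lambda+u)=\lambda^3-\frac32\lambda+t$ is invertible modulo $I$. Proposition \ref{prop: adjoint} and Lemma \ref{lem: defect} give $\frac14\in I$.
\end{proof}
\end{theorem}

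\subsection{Failure of coordinatization}

To exclude every choice of coordinates at once, we use a property which only depends on the commutator maps.

\begin{definition}\label{def: lie type}
A $\Phi$-graded group is \emph{of Lie type} if there are a Lie ring $\mathcal L=\bigoplus_{\gamma\in\Phi\cup\{0\}}\mathcal L_\gamma$, graded by the root lattice, and isomorphisms $x_\gamma:\mathcal L_\gamma\to U_\gamma$ with the following property. Whenever $\gamma+\gamma'$ is a root, the commutator of $x_\gamma(a)$ and $x_{\gamma'}(b)$ equals $x_{\gamma+\gamma'}([a,b])$ modulo the groups $U_{i\gamma+j\gamma'}$ with $i,j\ge1$ and $i+j\ge3$.
\end{definition}

The commutator relations attached to a cubic norm pair in \cite{Smet,DMW} have this property, with $\mathcal L$ the Lie algebra of the pair.

\begin{proposition}\label{prop: not lie}
For each product of Example \ref{ex: rings}, the $\Phi$-graded group $\Gamma$ is not of Lie type.
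\begin{proof}
Suppose that $\mathcal L$ exists. By the Campbell--Hausdorff formula, we can identify $\mathcal L_\gamma$ with $L_\gamma$ in such a way that brackets between non-opposite root spaces agree.

Let $\Phi$ be $A_2$ or $B_2$. Choose $e_{-\theta}$ such that $[e_\theta,e_{-\theta}]$ is the coroot of $\theta$, and form $h=[e_\theta\otimes t,e_{-\theta}\otimes1]$ in $\mathcal L$. If $\gamma$ and $\theta-\gamma$ are roots, the Jacobi identity in $\mathcal L$ shows that $h$ acts on $L_\gamma$ as multiplication by $t$. Since $h$ is a derivation and $L_\theta=[\fg_\gamma,\fg_{\theta-\gamma}\otimes k]$, it acts on $L_\theta$ as $2t$. Hence
\[ 2t(a*b)=(ta)*b+a*(tb)\]
whenever $a,b\in k$ or $a,b\in R'$. In type $A_2$, taking $a=s$ and $b=s^2$ gives $\epsilon_2=0$. In type $B_2$, taking $a=s$ and $b=s^{2n-1}$ gives $t\epsilon_n=\epsilon_{n+1}$, so all $\epsilon_n$ vanish. Both conclusions are false.

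Let $\Phi=G_2$. For $a\in\mathcal L_\alpha$ and $c\in\mathcal L_{-\alpha}$, the element $(\ad a)^3c$ has weight $2\alpha$, so it is $0$. Thus
\[X_a^3Y_c-3X_a^2Y_cX_a+3X_aY_cX_a^2-Y_cX_a^3=0.\]
Evaluating on $(1,0,0,0)$ and dividing by $6$, we obtain
\[ a\times(c\times a^\sharp)=N(a)c+T(a,c)a^\sharp,\]
which is one of the axioms of a cubic norm pair. By Lemma \ref{lem: defect}, it fails for $a=u$ and $c=1$.
\end{proof}
\end{proposition}

\subsection{Main theorem}

\begin{theorem}\label{thm: main}
The groups $\Gamma$ obtained from Example \ref{ex: rings} have properties (1)--(3) of Theorem (A). In each of the types $A_2$ and $B_2$, they fall into $2^{\aleph_0}$ isomorphism classes.
\begin{proof}
By Propositions \ref{prop: graded} and \ref{prop: not lie}, $\Gamma$ is $\Phi$-graded and not of Lie type. In type $G_2$ this excludes all cubic norm pairs. In type $A_2$, the elements $x_{ij}(a)=\exp(E_{ij}\otimes a)$ satisfy $[x_{ij}(a),x_{jl}(b)]=x_{il}(a*b)$, so $(R,*)$ coordinatizes $\Gamma$. This ring is not alternative, since $(s*s)*s^2\ne s*(s*s^2)$. This proves (1).

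Property (2) follows from Theorem \ref{thm: building}, Lemma \ref{lem: fg} and Theorem \ref{thm: simple}.

For (3), it remains to show that $X$ is exotic. Suppose that $X$ is the Bruhat--Tits building of a simple group over a local field. By \cite[Theorem 5.8]{Tits74}, the type-preserving automorphisms of $\partial X$ form an extension of a group of field automorphisms by a linear group. The automorphism group of a non-archimedean local field is profinite, so the infinite simple group $\Gamma$ would be linear. By Malcev's theorem, finitely generated linear groups are residually finite, a contradiction.

Finally, consider two sequences $\epsilon$ and $\epsilon'$ of the same type. Suppose that an isomorphism between the two groups matches the generators of Lemma \ref{lem: fg}. It then commutes with conjugation by $\widetilde W$. It also respects sums and brackets of positive root elements that it matches, since these operations are group words.

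Brackets with $\fg\otimes1$ and $\fg\otimes t$ do not depend on the sequence. Together with sums and $\widetilde W$, they produce all root elements from those of degree at most $r$. So the isomorphism sends $\exp\xi$ to $\exp\xi$ for every $\xi$ in a root space. The two brackets therefore agree on $L^+$, and $\epsilon=\epsilon'$.

A countable group has only countably many finite tuples of elements. Each isomorphism class thus arises from at most countably many of the $2^{\aleph_0}$ sequences.
\end{proof}
\end{theorem}

\end{document}
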